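\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\def\up{\uparrow}
\def\dn{\downarrow}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}

\title{On the few products, many sums problem in arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the weak Erd\H os--Szemer\'edi conjecture in every field, for sets whose size is at most a small power of the characteristic. Namely, for each $\eps>0$ there is $C$ such that $|AA|\le M|A|$ implies
$$|A\pm A|\ge C^{-1}M^{-C}|A|^{2-\eps},$$
provided that $|A|\le p^{1/C}$ in characteristic $p$. The same holds for $k$-fold sums, with the exponent $k-\eps$.

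For multiplicative subgroups of $\F_p^\times$ in this range, the previous exponents were $5/3$ for differences and $8/5$ for sums. The proof is entropic and uses neither incidence geometry nor the subspace theorem.
\end{abstract}

\section{Introduction}

Throughout, $A$ is a finite nonempty set of nonzero elements of a field $F$, and $A\pm A$, $AA$ are its sum, difference and product sets. The symbols $\ll,\gg,O$ hide constants, while $\lesssim,\gtrsim$ also hide powers of $\log|A|$. We write $x_+=\max(x,0)$.

Erd\H os and Szemer\'edi \cite{ES} conjectured that one of $A+A$ and $AA$ always has nearly quadratic size. Over the reals this was recently disproved by Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ}. Their examples do not affect the {\em weak} conjecture, also called {\em few products, many sums}. It predicts that $|AA|\le M|A|$ forces $|A\pm A|\gg_\eps M^{-C(\eps)}|A|^{2-\eps}$. In characteristic $p$ one has to assume that $A$ is small in terms of $p$.

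Murphy, Rudnev, Shkredov and Shteinikov \cite{MRSS} proved that real sets satisfy
\begin{equation}\label{mrss}
|A-A|^3|AA|^5\gtrsim|A|^{10},
\end{equation}
which gives the exponent $5/3$ in place of $2-\eps$. They also bounded the additive energy by $M^{8/5}|A|^{49/20}$, up to logarithms; see \cite{OSS} for a later improvement. Their arguments apply as well to subgroups $\Gamma\subset\F_p^\times$ of order at most $\sqrt p$.

In characteristic zero the weak conjecture is now a theorem. Bourgain and Chang \cite{BC} proved it for rational sets. Chang \cite{Ch} and Mudgal \cite{Mu} used the subspace theorem to reduce the real and complex cases to the weak polynomial Freiman--Ruzsa conjecture, which was proved by Gowers, Green, Manners and Tao \cite{GGMT}. See \cite{HMS} for an account and extensions.

These tools from Diophantine approximation are not available in $\F_p$, where even the case $M=1$ has been open. Heath-Brown and Konyagin \cite{HK} obtained the exponent $3/2$ for subgroups of order at most $p^{2/3}$. For $|\Gamma|\le\sqrt p$ one has
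\begin{equation}\label{old}
|\Gamma-\Gamma|\gtrsim|\Gamma|^{5/3},\qquad|\Gamma+\Gamma|\gtrsim|\Gamma|^{8/5},
\end{equation}
by \cite{SV} and \cite{Sh}, respectively. These are still the best exponents in the table of Cochrane, Cochrane and Spencer \cite{CCS}, which lists quadratic growth only for $|\Gamma|<\log_3p$. Lewko \cite{Le} has extended the Szemer\'edi--Trotter theorem to arbitrary fields, but to our knowledge incidence arguments have not passed $5/3$, even over the reals.

Our main result is as follows.

\begin{theorem}\label{main}
For every integer $k\ge2$ and every $\eps>0$ there is $C=C(k,\eps)$ with the following property. Let $F$ be a field and let $A\subset F^\times$ satisfy $|AA|\le M|A|$. If $F$ has characteristic $p>0$, suppose that $|A|\le p^{1/C}$. Then for any signs $\sigma_1,\dots,\sigma_k\in\{\pm1\}$,
$$|\sigma_1A+\dots+\sigma_kA|\ge C^{-1}M^{-C}|A|^{k-\eps}.$$
\end{theorem}

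The exponent $k$ is clearly best possible. In characteristic zero the statement is known and only the proof is new. In positive characteristic it gives, in particular, the next theorem.

\begin{theorem}\label{sub}
For every $k\ge2$ and $\eps>0$ there is $c>0$ such that each subgroup $\Gamma\subset\F_p^\times$ with $|\Gamma|\le p^c$ satisfies
$$|\Gamma\pm\Gamma|\ge c|\Gamma|^{2-\eps},\qquad|\underbrace{\Gamma+\dots+\Gamma}_{k}|\ge c|\Gamma|^{k-\eps}.$$
\end{theorem}

We should say what is not proved. The argument is by compactness and supplies no value of $C$. It therefore improves \eqref{old} only for $|\Gamma|\le p^{c}$, with some absolute $c>0$, and not all the way up to $\sqrt p$. It also gives no new bound for the additive energy.

\medskip
Here is the plan. Starting from the uniform distribution on $A\cup(-A)$, we repeatedly replace a random variable either by a sum of two copies of it, or by one copy conditioned on such a sum. An additive argument shows that if the sum set of $A$ is smaller than expected by a power, then some variable obtained in this way has doubling negligible compared to its entropy. An arithmetic argument shows that this is impossible. Roughly speaking, the entropies of linear forms in such variables behave like a height. A linear relation in $A$ then yields a nonzero number which is small both at a prime $\ell$ and at infinity, against the product formula.

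The two operations, their fibring inequality, and the use of arrays of copies come from the work of Gowers, Green, Manners and Tao \cite{GGMT,GGMT2}. Iterating the operations at random is Ar\i kan's polarisation \cite{Ar}. The use of the Frobenius congruence is borrowed from Dobrowolski \cite{Do}. Lemma \ref{end} adapts the sum-product arguments of \cite{BKT,GK}.

Besides Shannon's inequalities, we use three standard facts (see \cite{TV} for the first two):
\begin{itemize}
\item Pl\"unnecke's inequality: the $u$-fold product set of $A$ has at most $M^u|A|$ elements.
\item A nonzero polynomial of degree $d$ in $k$ variables has at most $d|A|^{k-1}$ zeros in $A^k$.
\item B\'ezout's inequality: $k$ polynomials in $k$ variables, of degrees $d_1,\dots,d_k$, have at most $d_1\cdots d_k$ common zeros with nonzero Jacobian.
\end{itemize}

\section{Entropy and descendants: basic lemmata}

Suppose that Theorem \ref{main} fails for some $k$ and $\eps$. Taking $C=\nu=1,2,\dots$ gives a sequence of counterexamples $(F,A,M)$. We suppress the index $\nu$, and may assume that the signs do not depend on it. A sum set is nonempty, so $|A|^k\ge\nu M^\nu$. Thus, as $\nu\to\infty$,
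\begin{equation}\label{counter}
|A|\to\infty,\qquad M=|A|^{o(1)},\qquad|\sigma_1A+\dots+\sigma_kA|\le|A|^{k-\eps},
\end{equation}
and the characteristic, unless it is zero, eventually exceeds any fixed power of $|A|$. Fix a prime $\ell>2k$. We may assume that the characteristic is never $\ell$. Implied constants may depend on $k$ and $\ell$. Entropies, and logarithms written without a base, are taken to the base $|A|$.

A {\em family} is an $F$-valued random variable together with a second random variable, its {\em label}; both take finitely many values. A {\em copy} of a family is an independent copy of this pair. {\em Every entropy and mutual information is conditioned on the labels of all the families involved.} The labels are omitted from the notation.

For a random variable $V$ and a family $W$, taken independent of $V$, put
$$\psi(V;W)=H(V+W)-H(W)=I(V;V+W).$$
This is unchanged when $V$ and $W$ are multiplied by the same element of $F^\times$, and it is at least $(H(V)-H(W))_+$. If $W$ is independent of the pair $(V,S)$, put $\psi(V;W\mid S)=H(V+W\mid S)-H(W)$.

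\begin{lemma}\label{psi}
Let $U,W,W',W_1,\dots,W_n$ be families, independent of one another and of $(V,S,V_1,\dots,V_n)$. Then
\begin{itemize}
\item[(i)] $\psi(V;W+W')\le\psi(V;W)$;
\item[(ii)] $\psi(V;W)\le\psi(V;U)+\psi(U;W)$;
\item[(iii)] $\psi(\sum V_s;\sum W_s)\le\sum\psi(V_s;W_s)$, even if the $V_s$ are dependent;
\item[(iv)] $\psi(V;W)-I(V;S)\le\psi(V;W\mid S)\le\psi(V;W)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i), the Kaimanovich--Vershik inequality \cite{KV}, is data processing. For (ii), use (i) in
$$\psi(V;W)\le H(V+U+W)-H(W)=\psi(V;U+W)+\psi(U;W).$$
The left-hand side of (iii) is at most
$$I\big((V_s)_s;(V_s+W_s)_s\big)=H\big((V_s+W_s)_s\big)-\sum H(W_s),$$
and subadditivity applies. Finally, $\psi(V;W)-\psi(V;W\mid S)=I(S;V+W)$ lies between $0$ and $I(S;V)$.
\end{proof}

Let $X$ be a family, $X'$ a copy, and $q\in\{1,\ell,\ell^2,\dots\}$. Define two new families:
\begin{itemize}
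\item $X^{\up q}$ is $X+qX'$, labelled by the labels of $X$ and $X'$;
\item $X^{\dn q}$ is $X$, labelled by those two labels and by the value of $X+qX'$.
\end{itemize}
By the chain rule,
$$\rho_q(X):=H(X^{\up q})-H(X)=H(X)-H(X^{\dn q})\in[0,H(X)].$$
We omit $q$ when $q=1$. A {\em descendant of $X$} is a family obtained from $X$ by finitely many of these operations, possibly none.

For $a,b\ge0$, let $X_{a,b}$ be the result of applying $\up\ell^{2^i}$ for each $0\le i<a$, and then $\up$ another $b$ times. This is a linear form in copies of $X$ in which each of $1,\ell,\dots,\ell^{2^a-1}$ occurs as a coefficient $2^b$ times. In particular, $X_{0,b}$ is a sum of $2^b$ copies of $X$. We often use the fact that adding independent terms to a random variable cannot lower its entropy.

\begin{lemma}\label{basic}
For any family $X$, and any powers $q,q'$ of $\ell$, the following hold.
\begin{itemize}
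\item[(i)] $\rho_{q'}(X^{\up q})+\rho_{q'}(X^{\dn q})\le2\rho_{q'}(X)$.
\item[(ii)] $\rho_q(X)\le2q\rho(X)$.
\item[(iii)] $\psi(X_{0,m};X_{0,m+b})\le2^{1-b}\rho(X_{0,m+b-1})$ for $m\ge0$, $b\ge1$.
\item[(iv)] If $V=\sum_{s=1}^n\ell^{i_s}V_s$, where $n\le2^a$ and $0\le i_s<2^a$, then
$$\psi(V;X_{a,a+b})\le\sum_s\psi(V_s;X_{0,b}).$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) This is the fibring inequality of \cite{GGMT}. Take four copies $X^{ij}$, with $i,j\in\{1,2\}$, and put
$$R_i=X^{i1}+qX^{i2},\qquad C_j=X^{1j}+q'X^{2j},\qquad S=R_1+q'R_2=C_1+qC_2.$$
Then
\begin{align*}
2H(X^{\up q'})=H(C_1,C_2)&=H(S)+H(C_1\mid S)\\
&\ge H(S)+H(C_1\mid R_1,R_2)=H\big((X^{\up q})^{\up q'}\big)+H\big((X^{\dn q})^{\up q'}\big).
\end{align*}
Now subtract $2H(X)=H(X^{\up q})+H(X^{\dn q})$.

(ii) Let $S_n$ be a sum of $n$ copies of $X$, and $f(n)=H(S_n)$. By Lemma \ref{psi}(i), $f$ is concave. Write $qX=X+\dots+X$ and use Lemma \ref{psi}(iii) to get
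$$\rho_q(X)\le H(qX+S_{q+1})-H(X)\le\psi(qX;S_q)+f(q+1)-f(1)\le2q\rho(X).$$

(iii) By concavity,
$$f(2^{m+b}+2^m)-f(2^{m+b})\le2^{1-b}\big(f(2^{m+b})-f(2^{m+b-1})\big).$$

(iv) Apply Lemma \ref{psi}(iii), with $W_s$ a copy of $\ell^{i_s}X_{0,b}$. The sum of the $W_s$ is a subsum of $X_{a,a+b}$, so Lemma \ref{psi}(i) completes the proof.
\end{proof}

Let $X_*$ be uniform on $B=A\cup(-A)$, with a trivial label. From now on, {\em descendant} means a descendant of $X_*$. Each descendant has the form $\lambda(\mathbf v)$ with label $\Lambda(\mathbf v)$. Here $\mathbf v$ is uniform on some $B^n$, while $\lambda$ is a linear form and $\Lambda$ a tuple of linear forms, with integer coefficients independent of $\nu$. Since $B=-B$, we may replace a descendant by its negative in any expression involving $\psi$.

There are countably many finite systems of integer linear forms in $\mathbf v$, and each has entropy bounded as $\nu\to\infty$. Passing to a subsequence, we assume that all these entropies converge. {\em Unless stated otherwise, $H,I,\psi,\rho_q$ now denote the limits.} The lemmata above remain valid for them, and $H(X_*)=1$.

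\section{Proof of Theorem \ref{main}}

The proof rests on three lemmata, which are proved in the next section. The first is purely additive.

\begin{lemma}\label{cube}
Let $X$ be a descendant and $J,b,t$ positive integers. Put $m=2^J$, $a=\lceil\log_2((J+1)\ell)\rceil$ and
\begin{gather*}
W=X_{a,a+b+m},\qquad\Psi=2^{a+1-b}\rho(X_{0,m+b-1}),\\
D=H\big((X_{0,m-1})^\dn\big)-H\big((X^\dn)_{0,m-1}\big).
\end{gather*}
There are numbers $e_0,\dots,e_J$, independent of $t$, with
$$e_0=H\big((X_{0,m-1})^\dn\big),\qquad e_J\le H(W)+\Psi,$$
such that for $0\le j<J$ one has $e_{j+1}\ge e_j-mD$ and
\begin{equation}\label{cubeineq}
\E\,\big(e_j-H(W')\big)_+\le\Psi+\frac t2\,(e_{j+1}-e_j+2mD).
\end{equation}
Here $W'$ is obtained from $W$ by $t$ operations, each chosen independently and uniformly from $\{\up,\dn\}$.
\end{lemma}

The other two lemmata use the multiplicative structure of $A$.

\begin{lemma}\label{frob}
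There are $\eta,C_0>0$, depending only on $k$ and $\ell$, with the following property. Let $X$ be a descendant and $n\ge2$ an integer. Put
$$b=\lceil C_0\log_2n\rceil,\qquad g=\lceil\eta n\rceil-1,\qquad q=\ell^{2^b+g},\qquad U=X_{b,(8k+1)b}.$$
Then
$$\rho_q(U)\le H(U)-H(X)+16\sum_{j=1}^{8k}\rho(X_{0,jb-1}).$$
\end{lemma}

\begin{lemma}\label{end}
For each $L\ge1$ there is $c(L)>0$ such that every descendant $X$ with $H(X)\le L$ satisfies $\rho(X)\ge c(L)H(X)$.
\end{lemma}

The main step is to remove the dependence on $L$.

\begin{proposition}\label{linear}
There is $c>0$ such that $\rho(X)\ge cH(X)$ for every descendant $X$.
\end{proposition}

\begin{proof}
Define
$$\Pi(X)=\sum_{i\ge0}\ell^{-i}\sqrt{\rho_{\ell^i}(X)}.$$
By Lemma \ref{basic}(ii), $\sqrt{\rho(X)}\le\Pi(X)\ll\sqrt{\rho(X)}$.

\medskip
{\sf Claim.} {\em There is $K$ such that from any descendant $X$ one can obtain a family $Y$ with $\Pi(Y)\le(1-1/K)\Pi(X)$, using at most $K$ operations, all with $q\le\ell^K$.}

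\medskip
Assume the claim, and iterate it to get $X=Y_0,Y_1,\dots$ with $\rho(Y_n)\ll(1-1/K)^{2n}\rho(X)$. By Lemma \ref{basic}(i),(ii), an operation at most doubles $\rho$, and changes $H$ by at most $2q\rho$. Hence $|H(Y_{n+1})-H(Y_n)|\ll_K\rho(Y_n)$. Summing over $n$ gives $|H(Y_n)-H(X)|\ll_K\rho(X)$ for all $n$. In particular the $H(Y_n)$ are bounded. Since $\rho(Y_n)\to0$, Lemma \ref{end} gives $H(Y_n)\to0$. So $H(X)\ll_K\rho(X)$, as required.

Suppose now that the claim is false. For each $K$ choose a counterexample $X=X^{(K)}$; necessarily $\rho(X)>0$. For the rest of this proof we measure entropies in units of $\rho(X)$, and $o(1)$ refers to $K\to\infty$. Passing to a subsequence, we may assume that $\rho_{\ell^i}(X)\to r(i)$ for each $i$. Note that $r(0)=1$.

\medskip
{\sf Step 1: stability.} We show that if $Y$ is obtained from $X$ by a fixed sequence of operations, then $\rho_{\ell^i}(Y)\to r(i)$ for each $i$.

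Use induction on the number of operations. If the assertion holds for $Y$, then $\Pi(Y)=\Pi(X)+o(1)$ by dominated convergence. Let $u_i,v_i,w_i$ be the square roots of the values of $\rho_{\ell^i}$ at $Y^{\up q},Y^{\dn q},Y$, respectively. By Lemma \ref{basic}(i), $u_i^2+v_i^2\le2w_i^2$, so $2w_i-u_i-v_i\ge0$. By the choice of $X$,
$$\sum_i\ell^{-i}(2w_i-u_i-v_i)=2\Pi(Y)-\Pi(Y^{\up q})-\Pi(Y^{\dn q})\le o(1).$$
Hence $(u_i-w_i)^2+(v_i-w_i)^2\le2w_i(2w_i-u_i-v_i)=o(1)$ for each $i$, which closes the induction.

Thus, along any fixed sequence of operations, $\up\ell^i$ raises the entropy by $r(i)+o(1)$, and $\dn\ell^i$ lowers it by $r(i)+o(1)$.

\medskip
{\sf Step 2: $r$ is almost linear.} Let $q=\ell^i$ and $q'=\ell^j$. The form $X^{\up qq'}$ is a subsum of $(X^{\up q})^{\up q'}$, so $r(i+j)\le r(i)+r(j)$.

Applying $\up q$ three times gives the coefficients $1,q,q^2,q^3$ with multiplicities $1,3,3,1$. Applying $\up q,\up q^2,\up,\up$ gives each of them four times. So $3r(i)\le r(i)+r(2i)+2$, that is, $r(2i)-2\ge2(r(i)-2)$.

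By subadditivity, $s=\lim r(i)/i=\inf_{i\ge1}r(i)/i$ exists. Iterating the last inequality gives $is\le r(i)\le is+2$. Consequently, for fixed $a,b$,
\begin{equation}\label{Hab}
H(X_{a,b})-H(X)=\sum_{i<a}r(2^i)+b+o(1)\le2^as+2a+b+o(1).
\end{equation}

\medskip
{\sf Step 3: $s=0$.} Fix $n$, apply Lemma \ref{frob} and let $K\to\infty$. By Step 1 and \eqref{Hab},
$$(2^b+g)s\le r(2^b+g)\le2^bs+O(b).$$
So $gs=O(\log_2n)$. As $g\ge\eta n-1$ and $n$ is arbitrary, $s=0$.

\medskip
{\sf Step 4: the contradiction.} Fix a large $J$ and apply Lemma \ref{cube} with $b=a$ and $t=J$. By Step 1,
$$D=o(1),\qquad\Psi=2+o(1),\qquad e_0=H(X)+m-2+o(1).$$
By \eqref{Hab} with $s=0$, we have $H(W)\le e_0+4a+2+o(1)$. Therefore $e_J\le e_0+O(a)$, and there is $j<J$ with $e_{j+1}-e_j\le O(a/J)$. For this $j$ the right-hand side of \eqref{cubeineq} is at most $O(a)$.

On the other hand, $e_j\ge e_0-o(1)\ge H(W)-O(a)$. Up to $o(1)$, the difference $H(W')-H(W)$ is the position of a simple random walk after $J$ steps. So the left-hand side of \eqref{cubeineq} is at least $c_1\sqrt J-O(a)$, with $c_1>0$ absolute. Since $a=O(\log_2J)$, this is a contradiction for large $J$.
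\end{proof}

We can now prove Theorem \ref{main}.

\begin{proof}
Let $\kappa$ be the infimum of $\rho(X)/H(X)$ over all descendants with $H(X)>0$. By Proposition \ref{linear}, $\kappa>0$.

We also have $\kappa<1$. Otherwise a sum of $2^j$ copies of $X_*$ has entropy $2^j$ for every $j$, and so, by subadditivity, a sum of $k$ copies has entropy $k$. But with probability at least $2^{-k}$ that sum lies in $\sigma_1A+\dots+\sigma_kA$. By \eqref{counter}, its entropy is at most $k-2^{-k}\eps$.

Choose a sequence of descendants $X$ with $\rho(X)/H(X)\to\kappa$. Below, $o(1)$ refers to this sequence, and implied constants may depend on $\kappa$. The quantity $\Delta(Y)=\rho(Y)-\kappa H(Y)$ is nonnegative for every descendant $Y$. By Lemma \ref{basic}(i),
$$\Delta(Y^\up)+\Delta(Y^\dn)\le2\Delta(Y).$$
So along any fixed sequence of operations $\up,\dn$ starting at $X$, we have $\Delta=o(H(X))$. Hence $\up$ multiplies the entropy by $1+\kappa$ and $\dn$ multiplies it by $1-\kappa$, up to errors $o(H(X))$.

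Fix a large $J$, and apply Lemma \ref{cube}, measuring entropies in units of $H(X_{0,m})$. Put $\delta=(1-\kappa)/(1+\kappa)$. Then
$$D=o(1),\qquad e_0=\delta+o(1),\qquad\Psi\le2^a\Big(\frac{1+\kappa}2\Big)^{b-1}+o(1).$$
Choose $b=O(\log_2J)$ so that the main term in the last bound is at most $\delta/5$. All $e_j$ are at least $\delta-o(1)$, so $\Psi\le e_j/4$.

The family $W$ is a sum of $2^{2a+b}$ dilated copies of $X_{0,m}$. So $H(W)$ and $e_J$ are at most $J^{O(1)}$. It follows that for some $j<J$,
$$e_{j+1}-e_j\le O\Big(\frac{\log_2J}J\Big)e_j.$$

Every descendant $Y$ has $\rho(Y)\ge\kappa H(Y)$. Therefore
$$\tfrac12\Big(\sqrt{H(Y^\up)}+\sqrt{H(Y^\dn)}\Big)\le\theta\sqrt{H(Y)},\qquad\theta=\tfrac12\big(\sqrt{1+\kappa}+\sqrt{1-\kappa}\big)<1.$$
Since $(e-x)_+\ge e-\sqrt{ex}$ for $e,x\ge0$, the left-hand side of \eqref{cubeineq} is at least $e_j-\theta^t\sqrt{e_jH(W)}$. This is at least $e_j/2$ for a suitable $t=O(\log_2J)$. Now \eqref{cubeineq} reads
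$$\frac{e_j}2\le\frac{e_j}4+O\Big(\frac{(\log_2J)^2}J\Big)e_j+o(1),$$
which is false for large $J$. So the counterexamples \eqref{counter} do not exist.
\end{proof}

\section{Proofs of main lemmata}

\subsection{Proof of Lemma \ref{cube}}

\begin{proof}
Take copies $X^\omega$ of $X$, indexed by $\omega\in\{0,1\}^m$. Put
$$S=\sum_\omega X^\omega,\qquad Z_i=\sum_\omega\omega_iX^\omega\quad(1\le i\le m),$$
and for $0\le j\le J$ put
$$Y_j=Z_1+\dots+Z_{2^j},\qquad e_j=H(Y_j\mid S).$$
The variables $Z_i$ and $S-Z_i$ are two copies of $X_{0,m-1}$. So $H(Z_i\mid S)=e_0=H((X_{0,m-1})^\dn)$.

Consider the $2^{m-1}$ edges of the cube in direction $i$, and for each edge the sum of the copies at its two ends. These sums determine $S$ and all $Z_{i'}$ with $i'\ne i$. Conditioned on them, $Z_i$ is the family $(X^\dn)_{0,m-1}$. Therefore
$$I\big(Z_i;(Z_{i'})_{i'\ne i}\mid S\big)\le D.$$

Fix $j<J$, and write $Y=Y_j$, $Y'=Y_{j+1}-Y_j$. These are sums of disjoint sets of the $Z_i$. By the chain rule, $I(Y;Y'\mid S)\le mD$. Hence $e_{j+1}\ge H(Y\mid S,Y')\ge e_j-mD$. The pairs $(Y,S)$ and $(Y',S)$ differ by a permutation of the copies, so $H(Y'\mid S)=e_j$, and
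\begin{equation}\label{tau}
\tau:=I(Y;Y'\mid S)+I(Y;Y+Y'\mid S)=e_{j+1}-e_j+2I(Y;Y'\mid S)\le e_{j+1}-e_j+2mD.
\end{equation}

For a descendant $V$, independent of the cube, put $\phi(V)=\psi(Y;V\mid S)=\psi(Y';V\mid S)$. Let $V'$ be a copy of $V$. Then
\begin{align*}
2H(V)+2\phi(V)&\ge H(Y+V,\,Y'+V'\mid S)\\
&=H(Y+Y'+V+V'\mid S)+H(Y+V\mid S,\,Y+Y'+V+V')\\
&\ge H(Y+V^\up\mid S,Y')+H(Y+V^\dn\mid S,Y+Y')\\
&\ge H(V^\up)+\phi(V^\up)+H(V^\dn)+\phi(V^\dn)-\tau.
\end{align*}
The last line is Lemma \ref{psi}(iv), applied conditionally on $S$. As $H(V^\up)+H(V^\dn)=2H(V)$, we get
$$\phi(V^\up)+\phi(V^\dn)\le2\phi(V)+\tau.$$
Iterating this $t$ times,
\begin{equation}\label{iter}
\E\,\big(e_j-H(W')\big)_+\le\E\,\phi(W')\le\phi(W)+\frac{t\tau}2\le\psi(Y_j;W)+\frac{t\tau}2.
\end{equation}

Finally, let $0\le j\le J$. The coefficient of each $X^\omega$ in $Y_j$ is an integer in $[0,2^J]$, so it has at most $J+1$ digits in base $\ell$. Thus $Y_j$ is a sum of at most $(J+1)\ell\le2^a$ terms $\ell^{i_s}V_s$, where $0\le i_s\le J$ and each $V_s$ is a subsum of $S$. By Lemma \ref{basic}(iv),(iii),
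$$\psi(Y_j;W)\le2^a\psi(X_{0,m};X_{0,m+b})\le\Psi.$$
With \eqref{tau} and \eqref{iter} this proves \eqref{cubeineq}. It also gives $e_J\le H(Y_J+W)\le H(W)+\Psi$.
\end{proof}

\subsection{Dilates of descendants}

In the rest of this section we work with finite $\nu$, before passing to the limit, and $o(1)$ refers to $\nu\to\infty$. The error terms may depend on the descendants and the integer parameters, but they are uniform in the field elements involved.

If $A$ is a subgroup, then descendants are invariant under multiplication by $A$. The next lemma substitutes for this invariance in general. It is the only place where the bound on $M$ is used.

\begin{lemma}\label{transfer}
Fix descendants $V_0,\dots,V_4$ and an integer $u\ge0$. Then $A$ can be partitioned into $|A|^{o(1)}$ parts so that, whenever $x,y$ lie in the same part,
$$\psi\big((x/y)^uV_0;V_4\big)\le4\sum_{i=0}^3\psi(V_i;V_{i+1})+o(1).$$
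\end{lemma}

\begin{proof}
Let $i\in\{1,3\}$ and write $(U,X,W)=(V_{i-1},V_i,V_{i+1})$. Recall that $X$ and its label are linear functions of a uniform $\mathbf v\in B^{n_i}$. Let $P_V$ denote the mass function of a variable $V$, conditional on the labels. For a given $\mathbf v$, which fixes the value $\xi$ of $X$ and its label, define
$$\alpha(\mathbf v)=\E\log\frac{P_X(\xi)}{P_{X+U}(\xi+U)},\qquad\beta(\mathbf v)=\E\log\frac{P_W(W)}{P_{X+W}(\xi+W)}.$$
The expectations are over $U$ and $W$, respectively, with their labels. The means of $\alpha$ and $\beta$ over $\mathbf v$ are $\psi(U;X)$ and $\psi(X;W)$.

We have $\beta\ge0$, as it is an average of relative entropies. By Jensen's inequality and $\sum_\xi P_{X+U}(\xi+U)\le1$, the mean of $|A|^{-\alpha}$ is at most $1$. So the negative part of $\alpha$ has mean at most $1/\ln|A|$. By Markov's inequality applied to $\alpha_++\beta$, there is a set $G_i\subset B^{n_i}$ of density at least $1/2$ on which
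$$\alpha,\beta\le\tau_i:=2\psi(U;X)+2\psi(X;W)+2/\ln|A|.$$

For nonempty $E\subset G_i$, let $X^E$ be the family defined like $X$, but with $\mathbf v$ uniform on $E$. By Gibbs' inequality,
\begin{align*}
H(X^E+U)&\le\E\log\frac1{P_{X+U}(X^E+U)}\le\tau_i+\E\log\frac1{P_X(X^E)}\le\tau_i+H(X^E)+\log\frac{|B|^{n_i}}{|E|},\\
H(X^E+W)&\le\E\log\frac1{P_{X+W}(X^E+W)}\le\tau_i+H(W).
\end{align*}
The last step in the first line holds because the relative entropy of $X^E$ with respect to $X$, conditional on the label, is at most that of the uniform law on $E$ with respect to the uniform law on $B^{n_i}$. So, if $E$ has density $|A|^{-o(1)}$,
\begin{equation}\label{thin}
\psi(V_{i-1};V_i^E)\le\tau_i+o(1),\qquad\psi(V_i^E;V_{i+1})\le\tau_i.
\end{equation}

Put $G=G_1\times G_3\subset B^n$, where $n=n_1+n_3$. By Pl\"unnecke's inequality, the dilates $x^uG$, for $x\in A$, all lie in one set $\Omega$ of size at most $(2M^{u+1}|A|)^n$. Their common density in $\Omega$ is $\delta=|A|^{-o(1)}$.

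Choose a maximal set $A_0\subset A$ for which the dilates $x_0^uG$, $x_0\in A_0$, have pairwise intersections of density less than $\delta^2/4$. By inclusion--exclusion, $|A_0|<\lceil2/\delta\rceil$. Assign to each $x\in A$ an $x_0\in A_0$ such that $x^uG\cap x_0^uG$ has density at least $\delta^2/4$. This defines the partition.

Let $x,y$ both be assigned to $x_0$. Write $x^uG_1\cap x_0^uG_1=x^uE=x_0^uE_0$. The sets $E,E_0\subset G_1$ have density $|A|^{-o(1)}$ in $B^{n_1}$. By linearity, $x^uV_1^E$ and $x_0^uV_1^{E_0}$ are the same family, up to a dilation of the label. Lemma \ref{psi}(ii) and \eqref{thin} give
$$\psi(x^uV_0;x_0^uV_2)\le\psi(V_0;V_1^E)+\psi(V_1^{E_0};V_2)\le2\tau_1+o(1).$$
In the same way, using $G_3$, we get $\psi(x_0^uV_2;y^uV_4)\le2\tau_3+o(1)$. One more application of Lemma \ref{psi}(ii) completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{frob}}

\begin{proof}
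Define $\eta>0$ by $2k=\ell^{1-\eta}$. Choose $C_0$ so that $2^b\ge\ell^2n(\ell n+1)^{2k}$ for all $n\ge2$. Write $\Sigma=\sum_{j=1}^{8k}\rho(X_{0,jb-1})$. By Lemma \ref{basic}(iii),
$$\sum_{j=0}^{8k-1}\psi(X_{0,jb};X_{0,(j+1)b})\le2^{1-b}\Sigma.$$
Apply Lemma \ref{transfer} to each of the quintuples $(X_{0,jb})_{4i\le j\le4i+4}$, where $0\le i<2k$, and to each $u\le\ell^kn$. Let $A'$ be the largest part in the common refinement of these partitions. Then $|A'|=|A|^{1-o(1)}$.

Call $\gamma\in F$ {\em admissible} if, up to sign, it is a product of $2k$ factors $(x/y)^u$ with $x,y\in A'$ and $0\le u\le\ell^kn$. For such $\gamma$, repeated use of Lemma \ref{psi}(ii) gives
$$\psi(\gamma X;X_{0,8kb})\le2^{3-b}\Sigma+o(1).$$
Call $z\in F$ {\em short} if it is a sum of at most $2^b$ terms $\gamma\ell^i$, with $\gamma$ admissible and $0\le i<2^b$. By Lemma \ref{basic}(iv), every short $z$ satisfies
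\begin{equation}\label{short}
\psi(zX;U)\le8\Sigma+o(1).
\end{equation}
We will find $z\ne0$ such that both $z$ and $qz$ are short.

Consider the map
$$\Phi(x_1,\dots,x_k)=\Big(\sum_{i=1}^k\sigma_ix_i^{\ell^j}\Big)_{0\le j<k}.$$
Its Jacobian is $\det(x_i^{\ell^j-1})$ times a power of $\ell$, up to sign. This is a nonzero polynomial, so it vanishes at only $O(|A'|^{k-1})$ points of $(A')^k$. By B\'ezout's inequality, $\Phi$ is $O(1)$-to-one on the remaining points. So $\Phi$ takes $|A|^{k-o(1)}$ values on $(A')^k$, while its first coordinate takes at most $|A|^{k-\eps}$ values by \eqref{counter}.

Hence there are $\mathbf x,\mathbf y\in(A')^k$ and $0\le j\le k-2$ such that $\Phi(\mathbf x)$ and $\Phi(\mathbf y)$ agree in coordinate $j$ but not in coordinate $j+1$. For $1\le i\le k$ put
$$w_i=\sigma_i(x_i/x_1)^{\ell^j},\qquad w_{k+i}=-\sigma_i(y_i/x_1)^{\ell^j}.$$
Since $\ell$ is odd,
$$w_1+\dots+w_{2k}=0,\qquad w_1^\ell+\dots+w_{2k}^\ell\ne0.$$
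Every monomial of degree $\ell n$ in the $w_i$ is admissible.

As $\ell$ is prime, $(\sum T_i)^\ell=\sum T_i^\ell+\ell P(T_1,\dots,T_{2k})$, where $P$ is a form of degree $\ell$ with nonnegative integer coefficients. Set
$$z=P(w_1,\dots,w_{2k})^n=(-\ell)^{-n}\big(w_1^\ell+\dots+w_{2k}^\ell\big)^n\ne0.$$

The polynomial $P^n$ has at most $(\ell n+1)^{2k}$ monomials, with coefficients less than $\ell^{\ell n}$. Writing these coefficients in base $\ell$ shows that $z$ is short.

The polynomial $(\sum T_i^\ell)^n$ has at most $(n+1)^{2k}$ monomials, with coefficients at most $(2k)^n=\ell^{(1-\eta)n}$. So $z$ is also a sum of at most $2^b$ terms $\gamma\ell^i$, with $\gamma$ admissible and $-n\le i\le-\eta n<-g$. Multiplication by $q=\ell^{2^b+g}$ moves these exponents into $[0,2^b)$. Thus $qz$ is short.

Let $U'$ be a copy of $U$. By Lemma \ref{psi}(i), and then \eqref{short} for $z$ and for $qz$,
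\begin{align*}
H(U)+\rho_q(U)&=H(U+q^{-1}U')\le H(zX+U+q^{-1}U')\\
&\le H(zX+U)+H(zX+q^{-1}U')-H(zX)\\
&\le2H(U)+16\Sigma-H(X)+o(1).
\end{align*}
Here we used $z\ne0$ to write $H(zX)=H(X)$. It remains to let $\nu\to\infty$.
\end{proof}

\subsection{Proof of Lemma \ref{end}}

\begin{proof}
For $\xi\in F$ put $h(\xi)=\psi(\xi X;X)$, so that $h(\pm1)=\rho(X)$. By Lemma \ref{psi}(ii),(iii),
$$h(\xi\xi')\le h(\xi)+h(\xi'),\qquad h(\xi+\xi')\le h(\xi)+h(\xi')+\rho(X),$$
and $h(1/\xi)=h(\xi)$ for $\xi\ne0$. Lemma \ref{transfer}, with $u=1$ and all $V_i=X$, gives a set $R\subset F$ of size $|A|^{1-o(1)}$ on which $h\le16\rho(X)+o(1)$.

The set $Q$ of ratios $(r_1-r_2)/(r_3-r_4)$, with $r_i\in R$ and $r_3\ne r_4$, contains $0$ and has at most $|R|^4$ elements. The characteristic is zero or exceeds $|R|^4$, so there is $\xi\in Q$ with $\xi+1\notin Q$. Then $R+(\xi+1)R$ has exactly $|R|^2$ elements. On this set, $h\ll\max_Rh+\rho(X)$. Repeating this step $O_L(1)$ times, we obtain a set $R'\subset F^\times$ with
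\begin{equation}\label{big}
|R'|\ge|A|^{16L+5},\qquad\max_{R'}h\ll_L\rho(X)+o(1).
\end{equation}

Call a value of $X$ {\em typical} for a given label if its conditional probability is at least $|A|^{-4L-1}$. Let $\pi$ be the probability that $X$ is typical. By Markov's inequality, $\pi\ge3/4$ for large $\nu$. Let $H_1$ and $H_0$ be the entropies of $X$ conditioned on its being typical and atypical, respectively, with $H_0=0$ if $\pi=1$. Then $H(X)\le\pi H_1+(1-\pi)H_0+o(1)$.

Let $X'$ be a copy of $X$, and fix the two labels. Each has at most $|A|^{4L+1}$ typical values. So the map $(x,x')\mapsto x+\xi x'$ is injective on pairs of typical values for all but at most $|A|^{16L+4}$ choices of $\xi$. These form a proportion $o(1)$ of $R'$.

Now condition on which of $X,X'$ are typical, and average over the labels and over $\xi\in R'$. If one of the two is atypical, we bound the entropy of $X+\xi X'$ below by the entropy of that one. This gives
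$$\E_\xi H(X+\xi X')\ge2\pi^2H_1+(1-\pi^2)H_0-o(1)\ge\tfrac32H(X)-o(1).$$
So $h(\xi)\ge\frac12H(X)-o(1)$ for some $\xi\in R'$. Compare this with \eqref{big} and let $\nu\to\infty$.
\end{proof}

\section{Sum sets of multiplicative subgroups}

Theorem \ref{sub} is the case $M=1$ of Theorem \ref{main}. The case $M=2$ covers incomplete orbits as well.

\begin{corollary}
For every $k\ge2$ and $\eps>0$ there is $c>0$ with the following property. If $N\le p^c$ and $g\in\F_p^\times$ has order at least $N$, then at least $cN^{k-\eps}$ residues modulo $p$ have the form $g^{n_1}+\dots+g^{n_k}$ with $1\le n_i\le N$.
\end{corollary}

\begin{remark}
The size condition in Theorem \ref{main} has to involve the characteristic and not only the order of the field, even when $A$ generates the field. Indeed, \cite{CCS} exhibits subgroups $\Gamma$ generating $\F_{p^{12}}$, of order about $p^6$, for which $|\Gamma+\Gamma|$ is about $|\Gamma|^{5/3}$. Beyond $p\ne\ell$, our proof uses the size of $p$ only in Lemma \ref{end}, but there it needs $p$ to exceed a large power of $|A|$. Whether $|\Gamma\pm\Gamma|\gg_\eps|\Gamma|^{2-\eps}$ for all subgroups of $\F_p^\times$ of order at most $\sqrt p$ remains open.
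\end{remark}

\end{document}
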